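\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\CIc}{C^\infty_{\rm c}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\title[Control for nonlinear Schr\"odinger equations on tori]
{Control for nonlinear Schr\"odinger equations on tori: large data in short time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the equation $(i\partial_t+\Delta)u=P(|u|^2)u+f$, where $P$ is a
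real polynomial, is globally exactly controllable on every flat torus, in every
time $T>0$, with $f$ supported in any given non-empty open set. The result holds
in all dimensions, for focusing and defocusing nonlinearities, and in all
subcritical spaces $H^s$, $s\geq0$. Earlier results for large data needed a time
depending on the data and a control region meeting every geodesic.
\end{abstract}

\maketitle

\section{Introduction}
\label{in}

This paper answers, on flat tori, two questions about the control of nonlinear
Schr\"odinger equations: whether large data require a long time, and whether they
require the geometric control condition. We show that they require neither.

Let $\Gamma\subset\R^d$ be a lattice, $d\geq1$, and let $P$ be a real polynomial
of degree $m\geq1$. We consider
\begin{equation}
\label{eq:nls}
(i\partial_t+\Delta)u=P(|u|^2)u+f,\qquad x\in\T^d:=\R^d/\Gamma ,
\end{equation}
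in the Sobolev spaces which are subcritical for scaling:
\begin{equation}
\label{eq:s}
s>\frac d2-\frac1m,\qquad s\geq0 .
\end{equation}
Solutions are taken in the standard space $Y^s\subset C([0,T];H^s(\T^d))$
recalled in \S\ref{spaces}, where they are unique.

\begin{thm}
\label{t:1}
Suppose that $\Omega\subset\T^d$ is open and non-empty, that $T>0$, and that $s$
satisfies \eqref{eq:s}. For all $u_0,u_1\in H^s(\T^d)$ there is
$f\in L^\infty([0,T];H^s(\T^d))$, supported in $[0,T]\times\Omega$, for which the
solution of \eqref{eq:nls} with $u(0)=u_0$ exists on $[0,T]$ and satisfies
\[ u(T)=u_1 . \]
\end{thm}

This includes the cubic equation in $L^2(\T^1)$, $H^1(\T^2)$ and $H^1(\T^3)$. No
conservation law is used, so it also applies to data whose uncontrolled evolution
blows up before time $T$. Placing a bounded domain inside a large torus gives a
result on control from the whole boundary:

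\begin{thm}
\label{t:2}
Suppose that $D\subset\R^d$ is open and bounded, and that $u_0,u_1$ are
restrictions to $D$ of functions in $H^s(\R^d)$, with $s$ as in \eqref{eq:s}. For
every $T>0$ there is $u\in C([0,T];H^s(D))\cap L^{2m+1}((0,T)\times D)$ with
\[ (i\partial_t+\Delta)u=P(|u|^2)u\ \text{ in }(0,T)\times D,\qquad
u(0)=u_0,\quad u(T)=u_1 . \]
\end{thm}

For the linear equation, control from any open set in any time goes back to Haraux
\cite{Ha}, Jaffard \cite{Ja} and Komornik \cite{Ko}. Rosier--Zhang \cite{RZ1,RZ2}
obtained the nonlinear result for small data. Large data were treated by
Dehman--G\'erard--Lebeau \cite{DGL} for defocusing equations on surfaces, and by
Laurent \cite{La1,La2} for cubic equations in dimensions one and three; see Le
Balc'h--Martin \cite{LM} and Loyola \cite{Lo} for more recent progress. In those
papers the solution is damped until it becomes small. The control time then
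depends on the size of the data, and $\Omega$ has to meet every geodesic. We refer
to the survey \cite{La3} for a discussion. In short time, approximate control was
obtained by Sarychev \cite{Sa}, with a force acting on a few Fourier modes and
hence on the whole torus, and by Coron--Xiang--Zhang \cite{CXZ}, in a one
dimensional semiclassical limit. To our knowledge Theorem \ref{t:1} is new even
for the defocusing cubic equation on the circle.

Our argument shares two ideas with the treatment of rough potentials by Bourgain--Burq--Zworski
\cite{BBZ}. The first is that high frequency waves
travelling in dense directions are seen from $\Omega$ with constants which do not
depend on the potential \cite[\S\S4.1, 4.2]{BBZ}. In terms of control, such waves
can be prescribed at will on top of any solution, however large. We let three of
them interact, and the nonlinearity produces a low frequency force on the whole
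torus. The second idea is that estimates of Zygmund type, uniform in the
frequency, carry a construction made for smooth objects over to rough ones
\cite[\S\S2, 5]{BBZ}. Here that leads to norms which are invariant under
translations in frequency.

The generation of new modes by the nonlinearity is the principle of the method of
Agrachev--Sarychev \cite{AS,Sa}. The resonant rectangles we use are those of
\cite{CKSTT}, and geometric optics in the Wiener algebra comes from \cite{CDS}.
The cubic equation in dimension one has no such resonances. There we use a single
wave, of frequency $K$ and amplitude $K^{\frac12}$, which drags the solution into
$\Omega$, in the spirit of Coron's return method \cite{Co}. We do not estimate the
size of $f$, and we do not treat curved manifolds.

In \S\ref{apri} we prove the nonlinear estimates. Approximate control is obtained
in \S\ref{res} when $md\geq2$, and in \S\ref{one} when $m=d=1$. The theorems are
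proved in \S\ref{exact}. The appendix contains a short proof of linear
observability, valid for every lattice.

\section{A priori estimates for the nonlinear equation}
\label{apri}

We write $L=i\partial_t+\Delta$ and $N(u)=P(|u|^2)u$, and denote by $\mu\neq0$ the
leading coefficient of $P$. Multiplying $u$ by $e^{iP(0)t}$ we can assume that
$P(0)=0$. The measure on $\T^d$ is normalized, and
$\Gamma^*=\{\xi:\xi\cdot\Gamma\subset2\pi\Z\}$. The {\em spectrum} of a function
is the set of its spatial frequencies. We fix
\[ \chi\in\CIc(\Omega),\qquad\chi\geq0,\qquad\textstyle\int_{\T^d}\chi=1 . \]
A {\em control} on an interval $I$ is an element of $L^\infty(I;H^s)$ supported in
$I\times\Omega$. In this section $I=[0,\delta]$, $0<\delta\leq1$, and constants do
not depend on $\delta$. We put
\[ \cD F(t)=-i\int_0^te^{i(t-t')\Delta}F(t')\,dt' . \]

\subsection{Function spaces}
\label{spaces}
For a right continuous $g:I\to\C$ let
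\[ \|g\|_{V^2}^2=\sup|g|^2+\sup_{t_0<\dots<t_n}\sum_l|g(t_{l+1})-g(t_l)|^2 . \]
Following \cite{HTT}, $Y^s$ is the space of $u\in C(I;H^s)$ for which
\[ \|u\|_{Y^s}^2:=\sum_{\xi\in\Gamma^*}\langle\xi\rangle^{2s}
\|e^{it|\xi|^2}\hat u(t,\xi)\|_{V^2}^2<\infty,\qquad Y:=Y^0 . \]
We use two facts from \cite[\S2]{HHK} and \cite[\S2]{HTT}. First, for
$F\in L^1(I;L^2)$,
\begin{equation}
\label{eq:dual}
\|\cD F\|_Y\leq C\sup_{\|w\|_Y\leq1}\Big|\int_I\int_{\T^d}F\bar w\Big|
\leq C\|F\|_{L^1L^2},
\end{equation}
where $w$ is only required to be right continuous in time. Second, an
$L^p_{t,x}$ estimate, $2<p<\infty$, for free solutions with spectrum in a given
set holds for all right continuous $u$ with spectrum in that set, with
$C_p\|u\|_Y$ in place of the $L^2$ norm of the data.

If the spectrum of $\phi$ lies in a cube of side $R\geq1$, then
\begin{equation}
\label{eq:BD}
\|e^{it\Delta}\phi\|_{L^p([0,1]\times\T^d)}\leq
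C_{p,\epsilon}R^{\frac d2-\frac{d+2}p+\epsilon}\|\phi\|_{L^2},\qquad
p\geq\tfrac{2(d+2)}d,\quad\epsilon>0 .
\end{equation}
This is the theorem of Bourgain--Demeter \cite[Theorems 2.2 and 2.4]{BD}; the
centre of the cube is irrelevant by Galilean invariance. For $d=1$ we also use
Bourgain's form of Zygmund's inequality, $X^{0,3/8}\subset L^4$ \cite{Bo}, which
gives
\begin{equation}
\label{eq:zyg}
\|e^{it\Delta}\phi\|_{L^4(I\times\T^1)}\leq C\delta^{\frac18}\|\phi\|_{L^2}.
\end{equation}

If $md\geq2$ we fix $\sigma$ with $\frac d2-\frac1m<\sigma<s$ and put
$q=2(d+2)/d$, $r=m(d+2)\geq q$. We apply \eqref{eq:BD} with $p=q$, and with $p$
slightly larger than $r$ followed by H\"older's inequality. This gives
$\epsilon,\gamma>0$ such that, for $u$ with spectrum in a cube of side $R$,
\begin{equation}
\label{eq:str}
\|u\|_{L^q}\leq CR^\epsilon\|u\|_Y,\qquad
\|u\|_{L^r}\leq C\delta^\gamma R^{\sigma-2\epsilon}\|u\|_Y,\qquad
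\frac2q+\frac{2m}r=1 .
\end{equation}
If $m=d=1$, then \eqref{eq:zyg} gives \eqref{eq:str} with $q=r=4$,
$\sigma=\epsilon=0$, $\gamma=\frac18$.

Our trajectories will be very large in $H^s$, so we measure errors in a weaker
norm:
\[ \|\phi\|_B=\inf\Big\{\sum_nR_n^\sigma\|\phi_n\|_{L^2}\ :\
\phi=\sum_n\phi_n\Big\}, \]
where each $\phi_n$ has spectrum in a cube of side $R_n\geq1$, with arbitrary
centre. Replacing $L^2$ by $Y$ defines a space $X$ of functions on $I\times\T^d$.
These are Banach spaces, and
\[ H^s\subset B\subset L^2,\qquad Y^s\subset X\subset Y\cap L^r,\qquad
\|u(t)\|_B\leq\|u\|_X,\qquad\|e^{it\Delta}\phi\|_X\leq\|\phi\|_B . \]
Trigonometric polynomials are dense in $B$, and multiplication by $e^{i\xi\cdot x}$
is an isometry of $B$. When $\sigma=0$ we have $B=L^2$ and $X=Y$, with equal
norms. Finally we put
\[ \|u\|_{A^p}=\sum_{\xi\in\Gamma^*}\|\hat u(\bullet,\xi)\|_{L^p(I)},\qquad
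\|u\|_Z=\inf_{u=u'+u''}\big(\delta^\gamma\|u'\|_X+\|u''\|_{A^{2m}}\big). \]
The space $A^\infty$ is an algebra, and $\|\cD F\|_X\leq C\|F\|_{A^1}$. A Fourier
multiplier bounded by $1$ is a contraction on each of these spaces.

\subsection{The multilinear estimate}

\begin{lem}
\label{l:multi}
Let $v\in X$, $v_1,\dots,v_{2m}\in Z$, and let $F=v\,v_1\cdots v_{2m}$, where any
factor may be replaced by its complex conjugate. Then
\[ \|\cD F\|_Y\leq C\|v\|_Y\prod_j\|v_j\|_Z,\qquad
\|\cD F\|_X\leq C\|v\|_X\prod_j\|v_j\|_Z . \]
\end{lem}

\begin{proof}
Since $r\geq2m+1$, the product is continuous from $X\times Z^{2m}$ to $L^1_{t,x}$.
Hence we can assume that $v$ has bounded spectrum and that each $v_j$ is of one of
two kinds. Either its spectrum lies in a cube of side $R_j$ and
$\delta^\gamma R_j^\sigma\|v_j\|_Y\leq1$, or $v_j=c(t)e^{i\xi\cdot x}$ with
$\|c\|_{L^{2m}}\leq1$, in which case we put $R_j=1$.

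Let $R=\max R_j$ and $\tilde v_j=R_j^{2\epsilon}v_j$, so that
\[ |v_1\cdots v_{2m}|\leq R^{-2\epsilon}\sum_j|\tilde v_j|^{2m}. \]
We tile $\R^d$ by cubes $Q$ of side $R$ and decompose $v=\sum v_Q$,
$w=\sum w_{Q'}$ in \eqref{eq:dual}. Each $Q$ interacts with a bounded number of
$Q'$, and conversely. By \eqref{eq:str}, $|\tilde v_j|^{2m}$ is bounded either in
$L^{r/2m}_{t,x}$ or in $L^1_tL^\infty_x$. In both cases
\[ \int_I\int_{\T^d}|\tilde v_j|^{2m}|v_Q||w_{Q'}|\leq
CR^{2\epsilon}\|v_Q\|_Y\|w_{Q'}\|_Y . \]
Since $\sum\|v_Q\|_Y^2=\|v\|_Y^2$, the Cauchy--Schwarz inequality gives the first
estimate.

For the second we can assume that the spectrum of $v$ lies in a cube too. Among
$v$ and the factors of the first kind, take the one with the largest cube, of side
$R'$, and let it play the role of $v$ in the first estimate. The spectrum of $F$
lies in a cube of side $(2m+1)R'$, and the claim follows.
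\end{proof}

As $\|1\|_Z\leq1$, the lemma applies to products with fewer factors. Every
monomial of $N$ has degree at least three, and hence, for $E=X$ or $E=Y$,
\begin{equation}
\label{eq:lip}
\|\cD(N(u+v)-N(u))\|_E\leq Ca^2\|v\|_E\quad\text{if }\ \|u\|_Z+\|v\|_Z\leq a\leq1 .
\end{equation}
Applied on short intervals this gives uniqueness of solutions in $X$. We also have
\begin{equation}
\label{eq:tame}
\|\cD N(u)\|_{Y^s}\leq Ca^2\|u\|_{Y^s}\quad\text{if }\ \|u\|_Z\leq a\leq\tfrac12 .
\end{equation}
For $s=0$ this is \eqref{eq:lip}. For $s>0$, let $\Pi_n$ be the projection on
$|\xi|\leq2^n$, and $\Pi_{-1}=0$. Then $\cD(N(\Pi_nu)-N(\Pi_{n-1}u))$ has spectrum
in $|\xi|\leq(2m+1)2^n$, and its $Y$ norm is at most
$Ca^2\|(\Pi_n-\Pi_{n-1})u\|_Y$. Summing in $n$ by Schur's test gives
\eqref{eq:tame}.

\subsection{Two perturbation results}
The first result passes from smooth approximate solutions to rough exact ones. Its
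constants do not depend on the frequencies present in the approximate solution.

\begin{prop}
\label{p:stab}
There are $c_*,C>0$ with the following property. Let $U,f,e$ be smooth on
$I\times\T^d$, with $LU=N(U)+f+e$, and let $u_0\in H^s$. If
\[ \|U\|_{A^{2m}}\leq c_*,\qquad
\varepsilon:=\|u_0-U(0)\|_B+\|e\|_{A^1}\leq c_*, \]
then \eqref{eq:nls} has a solution $u\in Y^s$ on $I$ with $u(0)=u_0$, and
$\|u-U\|_X\leq C\varepsilon$.
\end{prop}

\begin{proof}
Put $\Psi(u)=e^{it\Delta}u_0+\cD(N(u)+f)$, so that
\[ \Psi(U+v)-U=e^{it\Delta}(u_0-U(0))-\cD e+\cD(N(U+v)-N(U)). \]
By \eqref{eq:lip}, $\Psi$ is a contraction of the ball
$\|u-U\|_X\leq C\varepsilon$ if $C$ is large and then $c_*$ is small. On this
ball \eqref{eq:tame} gives $\|\Psi(u)\|_{Y^s}\leq C(u_0,f)+\frac12\|u\|_{Y^s}$. The
iterates $\Psi^n(U)$ are therefore bounded in $Y^s$. Their limit has finite $Y^s$
norm by Fatou's lemma, and is continuous in $H^s$ by dominated convergence.
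\end{proof}

The second result is the usual fixed point argument for control. For
$\psi\in\CIc((0,\delta))$ with $\psi\geq0$ and $\int\psi=1$, put
\begin{equation}
\label{eq:G}
S\phi=\psi(t)\chi(x)e^{it\Delta}\phi,\qquad
G=\int\psi(t)e^{-it\Delta}\chi e^{it\Delta}dt .
\end{equation}

\begin{prop}
\label{p:fix}
Let $\Pi$ be the projection on a set of frequencies. Suppose that $\Pi G\Pi$ has
an inverse on the range of $\Pi$, of norm at most $C_1$ both in $B$ and in $H^s$.
There is $c(C_1)>0$, independent of $\delta$, $\psi$ and $\Pi$, such that for
$u_0\in H^s$ with $\delta^\gamma\|u_0\|_B\leq c(C_1)$ some control on $I$ gives
$\Pi u(\delta)=0$.
\end{prop}

\begin{proof}
Expanding $\chi$ in Fourier series and using \eqref{eq:dual}, we see that $\cD S$
is bounded from $B$ to $X$ and from $H^s$ to $Y^s$, uniformly in $\psi$. Define
\begin{gather*}
\phi(u)=-i(\Pi G\Pi)^{-1}\Pi\big(u_0+e^{-i\delta\Delta}(\cD N(u))(\delta)\big),\\
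\Psi(u)=e^{it\Delta}u_0+\cD N(u)+\cD S\phi(u).
\end{gather*}
Since $(\cD S\phi)(\delta)=-ie^{i\delta\Delta}G\phi$, we have
$\Pi\Psi(u)(\delta)=0$. There is $C_2$, depending only on $C_1$, such that
\[ \|\Psi(0)\|_X\leq C_2\|u_0\|_B,\qquad
\|\Psi(u)-\Psi(u')\|_E\leq C_2\|\cD(N(u)-N(u'))\|_E \]
for $E=X$ and $E=Y^s$. On the ball $\|u\|_X\leq2C_2\|u_0\|_B$ we have
$\|u\|_Z\leq2C_2\,c(C_1)$. If $c(C_1)$ is small, then $\Psi$ is a contraction of
this ball by \eqref{eq:lip}, and the iterates $\Psi^n(0)$ are bounded in $Y^s$ by
\eqref{eq:tame}. As before the fixed point $u$ lies in $Y^s$. Hence
$\phi(u)\in H^s$, and $f=S\phi(u)$ is the required control.
\end{proof}

\section{Control by resonant waves}
\label{res}

In this section $md\geq2$. We show that one Fourier coefficient of the state can
be changed by any amount, in a short time, with little effect on the others.

\begin{prop}
\label{p:pulse}
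Let $u_0\in H^s$, $k\in\Gamma^*$, $c\in\C$ and $\varepsilon>0$. There are
$0<\delta<\varepsilon$ and $f\in\CIc((0,\delta)\times\Omega)$ such that the
solution of \eqref{eq:nls} with $u(0)=u_0$ exists on $[0,\delta]$ and
\[ \|u(\delta)-u_0-ce^{ik\cdot x}\|_B<\varepsilon . \]
\end{prop}

\subsection{Dense directions}
We call $\xi\in\R^d$ {\em dense} if $\xi\cdot\nu\neq0$ for all
$\nu\in\Gamma^*\setminus\{0\}$. By Kronecker's theorem every half-line with
direction $\xi$ is then dense in $\T^d$. The next lemma is a counterpart, for
control, of the estimates of \cite[\S\S4.1, 4.2]{BBZ}.

\begin{lem}
\label{l:tr}
Let $\xi$ be dense. For $\zeta$ near $\xi$ there are linear operators $\cT_\zeta$,
bounded on each $C^n(\T^d)$ uniformly in $\zeta$, such that
\[ \zeta\cdot\nabla\cT_\zeta a=a\quad\text{outside }\supp\chi . \]
\end{lem}

\begin{proof}
By compactness there is $\ell$ such that
$H_\zeta(x)=\int_0^\ell\chi(x+\lambda\zeta)d\lambda$ has a positive lower bound
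for $\zeta=\xi$, and hence for $\zeta$ near $\xi$. Put
\[ p(x,\lambda)=\frac{a(x)\chi(x+\lambda\zeta)}{H_\zeta(x)},\qquad
\cT_\zeta a(x)=\int_0^\ell\!\int_0^\lambda p(x-\lambda'\zeta,\lambda)\,
d\lambda'd\lambda . \]
Then
\[ \zeta\cdot\nabla\cT_\zeta a=\int_0^\ell\big(p(x,\lambda)-p(x-\lambda\zeta,
\lambda)\big)d\lambda=a(x)-\chi(x)\int_0^\ell\frac a{H_\zeta}(x-\lambda\zeta)\,
d\lambda .\qedhere \]
\end{proof}

\subsection{The choice of frequencies}
We use two phases $\theta=(\theta_1,\theta_2)$, depending on a parameter $K$ which
tends to infinity along a sequence, and a finite set $\cJ\subset\Z^2\setminus\{0\}$.

If $d\geq2$ we choose orthonormal vectors $\xi',\xi''$ such that $\xi'$, $\xi''$
and $\xi'+\xi''$ are dense. Almost every rotation of an orthonormal pair will do.
By recurrence of linear flows on $(\R^d/\Gamma^*)^2$, along some sequence
$K\to\infty$ there are $\eta',\eta''\in\Gamma^*$ with $\eta'=K\xi'+o(1)$ and
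$\eta''=K\xi''+o(1)$. In particular $\eta'\cdot\eta''=o(K)$. We put
\begin{gather*}
\theta_1=\eta'\cdot(x-2kt)-|\eta'|^2t,\qquad
\theta_2=\eta''\cdot(x-2kt)-|\eta''|^2t,\\
\cJ=\{(1,0),(0,1),(1,1)\}.
\end{gather*}
If $d=1$, so that $m\geq2$, we take $K\in\Gamma^*$ and put
\[ \theta_1=K(x-2kt),\qquad\theta_2=-K^2t,\qquad
\cJ=\{(n,n^2):n=1,2,4,5,6\}. \]

For $j\in\Z^2$ write $j\cdot\theta=\eta_j\cdot(x-2kt)-\tau_jt$, and let
$D_j=\tau_j-|\eta_j|^2$ and $E_j=e^{ik\cdot x+ij\cdot\theta}$. Then $\eta_j/K$ has
a limit $\xi_j$, and
\begin{equation}
\label{eq:conj}
L(aE_j)=(D_ja+2i\eta_j\cdot\nabla a+L_ka)E_j,\qquad L_k:=L+2ik\cdot\nabla-|k|^2 .
\end{equation}
In the two cases we have, respectively,
\[ D_j=(j_1-j_1^2)|\eta'|^2+(j_2-j_2^2)|\eta''|^2-2j_1j_2\,\eta'\cdot\eta'',\qquad
D_j=(j_2-j_1^2)K^2 . \]
Hence each $j\neq0$ is of one of two types:
\begin{itemize}
\item[(i)] $|D_j|\geq K^2$ for large $K$;
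\item[(ii)] $D_j=o(K)$ and $\xi_j$ is dense.
\end{itemize}
All elements of $\cJ$ are of type (ii). For $j$ of that type we write
$\cT_j=\cT_{\eta_j/K}$.

Let $\Phi(\theta)=\sum_{j\in\cJ}e^{ij\cdot\theta}$, and let $M$ be the constant
term of the trigonometric polynomial $|\Phi|^{2m}\Phi$. It counts the alternating
sums of $2m+1$ elements of $\cJ$ which vanish. The identities
\[ (1,0)-(1,1)+(0,1)=0,\qquad(1,1)-(4,16)+(2,4)-(5,25)+(6,36)=0, \]
completed if necessary by pairs of equal terms, show that $M>0$.

\subsection{Proof of Proposition \ref{p:pulse}}
Let $\varepsilon'>0$ be small, and choose a trigonometric polynomial $w_0$ with
$\|u_0-w_0\|_B<\varepsilon'$. Fix $\beta\in\CIc((0,1))$, $\beta\geq0$, with
$\int\beta^{2m+1}=1$, and $z\in\C$ with $\mu M|z|^{2m}z=ic$. Put
\[ b(t)=z\,\delta^{-\frac1{2m+1}}\beta(t/\delta),\qquad
w(t,x)=w_0(x)+ce^{ik\cdot x}\int_0^{t/\delta}\beta^{2m+1}, \]
so that $i\partial_tw=\mu M|b|^{2m}b\,e^{ik\cdot x}$. Regarding $\theta$ as an
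independent variable, we expand
\[ N\big(w+be^{ik\cdot x}\Phi(\theta)\big)=\sum_jF_j(t,x)E_j . \]
The sum is finite. The $F_j$ are smooth and independent of $K$, and for $j\neq0$
they vanish when $b(t)=0$. The part of $F_0E_0$ of degree $2m+1$ in $(b,\bar b)$
is exactly $i\partial_tw$. The other parts, and $\Delta w$, are
$O(\delta^{-\frac{2m}{2m+1}})$ in $A^\infty$. Hence
\begin{equation}
\label{eq:slow}
\|Lw-F_0E_0\|_{A^1}\leq C\delta^{\frac1{2m+1}},\qquad
\|w\|_{A^{2m}}+|\cJ|\,\|b\|_{L^{2m}}\leq C\delta^{\frac1{2m}-\frac1{2m+1}},
\end{equation}
with $C$ independent of $\delta$. We fix $\delta<\min(\varepsilon,1)$ so that both
right-hand sides are less than $\varepsilon'$.

We now let $K\to\infty$. Below, $o(1)$ refers to the norm of $A^\infty$. That norm
is unchanged under multiplication by $E_j$, and it is bounded by a multiple of the
norm of $L^\infty_tC^{d+1}_x$. The sign $\equiv$ denotes equality modulo smooth
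functions supported in $\supp b\times\supp\chi$.

For $j\in\cJ$ put $\varphi_j=\exp(iD_j\cT_j(1)/2K)$. Then $\varphi_j\to1$ in
$C^\infty(\T^d)$, and $D_j\varphi_j+2i\eta_j\cdot\nabla\varphi_j=0$ outside
$\supp\chi$. By \eqref{eq:conj}, the function
$U^0=w+b\sum_{j\in\cJ}\varphi_jE_j$ satisfies
\[ LU^0-N(U^0)\equiv(Lw-F_0E_0)-\sum_{j\neq0}\tilde F_jE_j+o(1), \]
where $\tilde F_j=F_j-L_kb$ for $j\in\cJ$, and $\tilde F_j=F_j$ otherwise. Define
\[ U=U^0+\sum_{j\neq0}y_jE_j,\qquad
y_j=\begin{cases}\tilde F_j/D_j,&j\text{ of type (i)},\\
\cT_j\tilde F_j/(2iK),&j\text{ of type (ii)}.\end{cases} \]
In $C^\infty$ we have $y_j=O(K^{-2})$ in the first case and $y_j=O(K^{-1})$ in the
second. In both, \eqref{eq:conj} gives $L(y_jE_j)\equiv\tilde F_jE_j+o(1)$. Since
$U^0$ is bounded in the algebra $A^\infty$, we also have $N(U)-N(U^0)=o(1)$. Thus
\[ LU=N(U)+f+e,\qquad f\in\CIc((0,\delta)\times\Omega),\qquad
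e=Lw-F_0E_0+o(1). \]
Moreover $U(0)=w_0$ and $U(\delta)=w_0+ce^{ik\cdot x}$. For large $K$,
\eqref{eq:slow} gives $\|e\|_{A^1}<\varepsilon'$ and
$\|U\|_{A^{2m}}<\varepsilon'$. If $2\varepsilon'\leq c_*$, Proposition
\ref{p:stab} provides the solution $u$, and
\[ \|u(\delta)-u_0-ce^{ik\cdot x}\|_B\leq\|u-U\|_X+\|w_0-u_0\|_B\leq
(2C+1)\varepsilon' . \]
Here $C$ is the constant of Proposition \ref{p:stab}, so it remains to take
$\varepsilon'$ small. \qed

\section{The cubic equation in dimension one}
\label{one}

Now $d=1$, $N(u)=\mu|u|^2u$ and $B=L^2$. The method of \S\ref{res} does not apply,
since $n_1-n_2+n_3=n_1^2-n_2^2+n_3^2=0$ forces $n_1n_3=0$. We prove instead

\begin{prop}
\label{p:flush}
For $u_0\in H^s(\T^1)$ and $\varepsilon>0$ there is a control, on an interval of
length less than $\varepsilon$, which takes $u_0$ to a state of $L^2$ norm less
than $\varepsilon$.
\end{prop}

The idea is that a wave of speed $2K$ and density $K\rho(t-x/2K)$ acts on the rest
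of the solution as the potential $2\mu K\rho(t)-\mu\rho'(t)x+O(1/K)$. The first
term only changes the phase. The second is a uniform field, which can move the
solution as far as we wish.

\subsection{Reaching a smooth state}

\begin{lem}
\label{l:smooth}
For $u_0\in H^s(\T^1)$ and all small $\delta>0$ there is a control on $[0,\delta]$
for which $u(\delta)$ is a trigonometric polynomial.
\end{lem}

\begin{proof}
Take $\delta$ with $\delta^\gamma\|u_0\|_{L^2}\leq c(2)$, in the notation of
Proposition \ref{p:fix}, and fix $\psi$. The $(\xi+\nu,\xi)$ entry of the matrix
of $G$ is
\[ \hat\chi(\nu)\int\psi(t)e^{it\nu(2\xi+\nu)}dt . \]
It equals $1$ for $\nu=0$. For $\nu\neq0$ it is bounded by $|\hat\chi(\nu)|$ and
tends to $0$ as $|\xi|\to\infty$. Let $\Pi$ be the projection on $|\xi|>n$.
Summing over $\nu$, we see that $\Pi G\Pi-\Pi\to0$ in norm on $L^2$ and on $H^s$
as $n\to\infty$. For large $n$ Proposition \ref{p:fix} applies with $C_1=2$.
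\end{proof}

\subsection{An approximate solution on the line}
Let $W$ be the solution of $LW=\mu|W|^2W$ on $[0,\delta]\times\R$ with given data
in $\CIc(\R)$. It is smooth, and $W(t)\in L^2(\R)$; see \cite{Ca}. Let
$\alpha\in\CIc((0,\delta);\R)$ and $\rho=\alpha^2$. The Avron--Herbst transform
\cite{AH},
\begin{equation}
\label{eq:w}
w(t,x)=\exp\Big(i\mu\rho(t)x-\frac{i\mu^2}2\int_0^t\rho^2\Big)\,
W\Big(t,x-2\mu\int_0^t\rho\Big),
\end{equation}
satisfies
\begin{equation}
\label{eq:stark}
Lw=\mu|w|^2w-\big(\mu\rho'x+\tfrac12\mu^2\rho^2\big)w .
\end{equation}
For the rest of this section we put
\[ \theta=Kx-K^2t,\qquad a_0=\alpha(t)e^{i\mu\rho(t)x/2},\qquad
\cR(U)=LU-\mu(|U|^2-2K\rho)U . \]
If $\cR(U)=0$, then $\exp(-2i\mu K\int_0^t\rho)\,U$ solves the cubic equation. We
write ${\mathcal O}(K^\lambda)$ for a sum $\sum y_je^{ij\theta}$, over a fixed
finite set of integers $j$, in which the $K^{-\lambda}y_j$ are bounded with all
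derivatives on compact subsets of $[0,\delta]\times\R$.

\begin{lem}
\label{l:wkb}
There is $U=K^{\frac12}a_0e^{i\theta}+w+{\mathcal O}(K^{-\frac12})$, equal to $w$
for $t\notin\supp\alpha$, such that $\cR(U)={\mathcal O}(K^{-1})$.
\end{lem}

\begin{proof}
Let $a_2=-\frac\mu2a_0^2\bar w$, and let $a_1$ solve the real linear ordinary
differential equation
\begin{equation}
\label{eq:a1}
2i\partial_xa_1-\mu a_0^2\bar a_1=2\mu|w|^2a_0-La_0,\qquad a_1|_{x=0}=0 .
\end{equation}
We multiply \eqref{eq:a1} by $\bar a_0$ and take imaginary parts. As
$|a_0|^2=\rho$ and $2i\partial_xa_0=-\mu\rho a_0$, we get
$2\partial_x\Re(\bar a_0a_1)=-\Im(\bar a_0La_0)=-\rho'/2$. Hence
$a:=a_0+K^{-1}a_1$ satisfies
\begin{equation}
\label{eq:dens}
K(|a|^2-\rho)=-\tfrac12\rho'x+{\mathcal O}(K^{-1}).
\end{equation}
We start with $U=w+K^{\frac12}ae^{i\theta}+K^{-1}a_2e^{2i\theta}$. Using
\begin{equation}
\label{eq:Lj}
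L(ye^{ij\theta})=\big((j-j^2)K^2y+2ijK\partial_xy+Ly\big)e^{ij\theta},
\end{equation}
we find $\cR(U)=\sum_{j=-2}^4R_je^{ij\theta}$, where
\begin{align*}
R_0&=Lw-\mu\big(|w|^2w+2K(|a|^2-\rho)w+a_0^2\bar a_2\big)+{\mathcal O}(K^{-1}),\\
R_1&=K^{\frac12}\big(2iK\partial_xa+La-\mu(K|a|^2-2K\rho+2|w|^2)a\big)
+{\mathcal O}(K^{-\frac12}),\\
R_2&=-K(2a_2+\mu a_0^2\bar w)+{\mathcal O}(1).
\end{align*}
By \eqref{eq:stark} and \eqref{eq:dens}, $R_0={\mathcal O}(K^{-1})$. The equations
for $a_0$ and $a_1$ give $R_1={\mathcal O}(K^{-\frac12})$, and the choice of $a_2$
gives $R_2={\mathcal O}(1)$. By inspection
\[ R_{-1}={\mathcal O}(K^{\frac12}),\qquad R_3={\mathcal O}(K^{-\frac12}),\qquad
R_{-2},\,R_4={\mathcal O}(K^{-1}). \]

Adding $ye^{ij\theta}$ to $U$, with $y={\mathcal O}(K^{-\frac32})$, changes
$\cR(U)$ by
\[ \big((j-j^2)K^2y+2ijK\partial_xy\big)e^{ij\theta}
-\mu Ka_0^2\bar y\,e^{i(2-j)\theta}+{\mathcal O}(K^{-1}). \]
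We work modulo ${\mathcal O}(K^{-1})$. The choice $j=2$, $y=R_2/2K^2$ removes
$R_2$. The choice $j=-1$, $y=R_{-1}/2K^2$ removes $R_{-1}$, and leaves errors
${\mathcal O}(K^{-\frac12})$ in the harmonics $-1$ and $3$. These are removed in
the same way, with $y={\mathcal O}(K^{-\frac52})$. Finally we remove $R_1$ by
taking $j=1$ and solving
\[ 2i\partial_xy-\mu a_0^2\bar y=-R_1/K,\qquad y|_{x=0}=0 . \]
All the terms added to $w$ vanish for $t\notin\supp\alpha$.
\end{proof}

\subsection{The linearized equation}
The equation linearized at $U$ has coefficients of size $K$, so Gronwall's
inequality would lose $e^{CK}$. No loss occurs, because the resonant frequencies
cross a bounded interval in time $O(1/K)$. We prove this with a weight of the kind
introduced by Doi \cite{Do}.

\begin{lem}
\label{l:lin}
Let $c_0,\dots,c_3\in\CIc([0,\delta]\times\R)$ and
\[ \cV v=Kc_0e^{2i\theta}\bar v+K^{\frac12}\big(c_1e^{i\theta}v+c_2e^{-i\theta}v
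+c_3e^{i\theta}\bar v\big). \]
There is $C$ such that for all large $K$, all $t\leq\delta$ and all
$v\in C^1([0,t];H^2(\R))$ with $v(0)=0$,
\[ \|v(t)\|_{L^2}\leq C\int_0^t\|(Lv-\cV v)(t')\|_{L^2}\,dt' . \]
\end{lem}

\begin{proof}
Put $F=Lv-\cV v$. Norms are those of $L^2(\R)$ at a fixed time, and $\simeq$
denotes equality up to terms of norm at most $C(\|v\|+\|F\|)$. For a symbol
$a(x,\xi)$, bounded with all derivatives, $a^w=a^w(x,D_x/K)$ is its Weyl
quantization. In operator norm, $a^wb^w=(ab)^w+O(K^{-1})$ and
$\|a^w\|\leq\sup|a|+o(1)$, uniformly on bounded sets of symbols
\cite[Chapters 4 and 13]{Zw}. We write
\[ v^\sharp=e^{2i\theta}\bar v,\qquad a^\sharp(x,\xi)=\bar a(x,2-\xi),\qquad
\text{so that }\ (a^wv)^\sharp=(a^\sharp)^wv^\sharp . \]
Let $\kappa=1+\sup\langle x\rangle^2|c_0|$, $\Lambda=2\kappa+1$, and
\[ \omega=\exp\Big(-\frac{\Lambda\xi\arctan x}{1+\xi^2}\Big),\qquad
g=\frac\xi{\langle x\rangle\langle\xi\rangle},\qquad\text{so that }\
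\xi\partial_x\omega=-\Lambda g^2\omega . \]
At $\xi=1$ we have $\omega/(\omega^\sharp gg^\sharp)=2\langle x\rangle^2$. We can
therefore choose $p\in\CIc(\R;[0,1])$, equal to $1$ near $\xi=1$, with support so
small that
\[ n_0:=\frac{c_0\,p(\xi)\,\omega}{\omega^\sharp gg^\sharp}\quad
\text{is smooth and satisfies}\quad|n_0|\leq3\kappa . \]

We first remove the non-resonant part of the largest term. From \eqref{eq:Lj},
\[ Lv^\sharp=-2(D_x-K)^2v^\sharp-(Lv)^\sharp . \]
Put $\tilde p(\xi)=(1-p(\xi))/2(\xi-1)^2$ and
$v_1=v+K^{-1}c_0\tilde p^wv^\sharp$. Since $\xi\tilde p(\xi)$ is bounded and
$K^{-1}Lv\simeq0$, we have $L(v_1-v)\simeq-Kc_0(1-p)^wv^\sharp$. Also
$\|v_1-v\|\leq C\|v\|/K$, and hence
\[ Lv_1\simeq Kc_0p^wv_1^\sharp+K^{\frac12}\sum_{l=1}^3c_lJ_lv_1, \]
where $J_1v=e^{i\theta}v$, $J_2v=e^{-i\theta}v$, $J_3v=e^{i\theta}\bar v$.

Now put $z=\omega^wv_1$. For large $K$ the norms of $z$ and $v$ are comparable,
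and $\|v_1-(1/\omega)^wz\|\leq C\|v\|/K$. The exact formula
$[L,\omega^w]=2iK(\xi\partial_x\omega)^w$ gives
\[ Lz\simeq-2i\Lambda K(g^w)^2z+Kg^wn_0^w(g^wz)^\sharp
+K^{\frac12}\sum_{l=1}^3n_l^wJ_lz, \]
with symbols $n_l$ compactly supported in $x$. We have $J_lg^w=g_l^wJ_l$, where
$g_1,g_2,g_3$ are $g(x,\xi-1)$, $g(x,\xi+1)$, $g(x,1-\xi)$. Since $g^2+g_l^2$ is
bounded below on $\supp n_l$, we can write $n_l=gn_l'+n_l''g_l$ with bounded
symbols $n_l',n_l''$. Consequently
\[ |\langle n_l^wJ_lz,z\rangle|\leq C\|g^wz\|\|z\|+CK^{-1}\|z\|^2 . \]
For large $K$ we have $\|n_0^w\|\leq4\kappa$, and so
\[ \begin{split}
\partial_t\|z\|^2=2\Im\langle Lz,z\rangle
&\leq(8\kappa-4\Lambda)K\|g^wz\|^2+CK^{\frac12}\|g^wz\|\|z\|\\
&\qquad+C\|z\|(\|z\|+\|F\|)\\
&\leq C'\|z\|(\|z\|+\|F\|),
\end{split} \]
because $8\kappa-4\Lambda=-4$. Gronwall's inequality finishes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{p:flush}}
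By Lemma \ref{l:smooth}, used on an interval of length less than $\varepsilon/2$,
we can assume that $u_0$ is smooth. Write $\T^1=\R/\ell\Z$, with $0\in\Omega$. Fix
$\delta<\min(\varepsilon/2,1)$ and choose $W(0)\in\CIc(\R)$ equal to $u_0$ on
$[0,\ell]$. Since $W(\delta)\in L^2(\R)$, \eqref{eq:w} shows that we can fix
$\alpha$, with $\int\alpha^2$ large, so that
\begin{equation}
\label{eq:gone}
\|w(\delta)\|_{L^2([0,\ell])}<\varepsilon/2 .
\end{equation}

Let $U$ be given by Lemma \ref{l:wkb}, and let $\chi_1\in\CIc(\R)$ equal $1$ on
$[0,\ell]$. On the line we solve
\[ Lv=\chi_1\big(N(U+v)-N(U)-2\mu K\rho v-\cR(U)\big),\qquad v(0)=0 . \]
Then $\cR(U+v)=0$ for $x\in[0,\ell]$. The coefficients are smooth and compactly
supported, so there is a maximal solution lying in every $H^n(\R)$. By the energy
estimates in $H^n$, it continues as long as $\|v\|_{L^4_tL^\infty_x}$ is finite.
The form of $U$ gives the pointwise bound
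\begin{equation}
\label{eq:pt}
|Lv-\cV v|\leq C\big(1+K^{\frac12}|v|+|v|^2\big)|v|+CK^{-1}|\chi_1|,
\end{equation}
where $\cV$ is as in Lemma \ref{l:lin}, with
\[ (c_0,c_1,c_2,c_3)=\mu\chi_1\,(a_0^2,\ 2a_0\bar w,\ 2\bar a_0w,\ 2a_0w). \]

Suppose that $\|v\|_{L^4([0,t];L^\infty)}\leq K^{-\frac12}$. Lemma \ref{l:lin},
\eqref{eq:pt} and Gronwall's inequality give
\begin{equation}
\label{eq:v}
\|v\|_{L^\infty([0,t];L^2)}\leq C/K .
\end{equation}
On a subinterval $I'$ of length at most $1/K$ we then have
$\|Lv\|_{L^1(I';L^2)}\leq C/K$. The Strichartz estimate on the line \cite{Ca},
\[ \|v\|_{L^4(I';L^\infty)}\leq C\big(\|v\|_{L^\infty(I';L^2)}
+\|Lv\|_{L^1(I';L^2)}\big), \]
summed in $\ell^4$ over $O(K)$ such intervals, gives
$\|v\|_{L^4([0,t];L^\infty)}\leq CK^{-\frac34}$. For large $K$ this improves the
assumption. By continuity $v$ exists on $[0,\delta]$, and \eqref{eq:v} holds there.

Choose $\chi_0\in\CIc((0,\ell);[0,1])$ such that, on $\T^1$,
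$\supp(1-\chi_0)\subset\Omega$. Define a smooth function on $[0,\delta]\times\T^1$
by
\[ u=\chi_0\,e^{-2i\mu K\int_0^t\rho}\,(U+v)+(1-t/\delta)(1-\chi_0)u_0 . \]
Then $u(0)=u_0$, and $f:=Lu-N(u)$ is smooth and supported in
$[0,\delta]\times\Omega$. Since $U(\delta)=w(\delta)$, \eqref{eq:gone} and
\eqref{eq:v} give $\|u(\delta)\|_{L^2}<\varepsilon$ for large $K$. \qed

\section{From approximate to exact control}
\label{exact}

\subsection{Data which are small in the weak norm}
The states reached in \S\S\ref{res} and \ref{one} are small in $B$ but need not be
small in $H^s$. We therefore need the following form of local controllability.

\begin{prop}
\label{p:loc}
For $0<T_0\leq1$ there is $\varepsilon_0>0$ such that every $u_0\in H^s$ with
$\|u_0\|_B\leq\varepsilon_0$ is taken to $0$ by a control on $[0,T_0]$.
\end{prop}

\begin{proof}
Let $G$ be given by \eqref{eq:G} with $\delta=T_0$. By Proposition \ref{p:fix}
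with $\Pi$ the identity, it suffices to show that $G$ has an inverse which is
bounded on $B$ and on $H^s$. By Proposition \ref{p:obs} below,
\[ \langle G\phi,\phi\rangle=\int\!\!\int\psi\chi|e^{it\Delta}\phi|^2
\geq c\|\phi\|_{L^2}^2, \]
so $G$ is invertible on $L^2$. We now use a standard argument for the off-diagonal
decay of inverse matrices, compare \cite{Ja2}. Let $\tau_y\phi=\phi(\bullet+y)$.
The operator $\tau_yG\tau_{-y}$ is obtained from $G$ by translating $\chi$, so it
is a smooth function of $y\in\T^d$ in operator norm. The same is then true of its
inverse $\tau_yG^{-1}\tau_{-y}$. Expanding that in Fourier series in $y$ we obtain
\[ G^{-1}=\sum_{\nu\in\Gamma^*}e^{i\nu\cdot x}g_\nu(D_x),\qquad
\sup|g_\nu|=O(\langle\nu\rangle^{-\infty}). \]
The $\nu$-th term has norm at most $\sup|g_\nu|$ on $B$, and at most
$C\langle\nu\rangle^s\sup|g_\nu|$ on $H^s$.
\end{proof}

\subsection{Proofs of Theorems \ref{t:1} and \ref{t:2}}
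Let $T_0=\min(T/4,1)$, let $\varepsilon_0$ be given by Proposition \ref{p:loc},
and put $\varepsilon=\min(T_0,\varepsilon_0/2)$.

If $md\geq2$, choose a trigonometric polynomial with
$\|u_0+\sum_{l=1}^nc_le^{ik_l\cdot x}\|_B<\varepsilon$. We apply Proposition
\ref{p:pulse} successively with $(k_l,c_l)$, $1\leq l\leq n$, and with
$\varepsilon/n$ in place of $\varepsilon$. In time less than $T_0$ this takes
$u_0$ to a state in $H^s$ whose norm in $B$ is less than $\varepsilon_0$. If
$m=d=1$ the same follows from Proposition \ref{p:flush}. Proposition \ref{p:loc}
then takes that state to $0$, where we leave it until time $T/2$.

In the same way $\bar u_1$ can be taken to $0$ in time $T/2$. Since $P$ is real,
\eqref{eq:nls} is invariant under $(u,f)(t)\mapsto(\bar u,\bar f)(T-t)$. This
gives a control on $[T/2,T]$ taking $0$ to $u_1$, and Theorem \ref{t:1} is proved.

For Theorem \ref{t:2}, extend $u_0,u_1$ to compactly supported elements of
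$H^s(\R^d)$. Take a torus whose fundamental cube contains their supports and
$\overline D$ in its interior. We apply Theorem \ref{t:1} with
$\Omega=\T^d\setminus\overline D$ and restrict the solution to $D$. It lies in
$L^{2m+1}$ because $Y^s\subset L^r$. \qed

\appendix
\section{Linear observability on an arbitrary flat torus}

The following result is classical \cite{Ha,Ja,Ko}, but it is usually stated for
rectangular lattices. We include a short proof which applies to any lattice. See
Burq--Zhu \cite{BZh} for a related use of Galilean transformations.

\begin{prop}
\label{p:obs}
For every $T>0$ and every $\chi\in C^\infty(\T^d)$ with $\int\chi=1$ there is $C$
such that $\|\phi\|_{L^2}\leq C\|\chi e^{it\Delta}\phi\|_{L^2((0,T)\times\T^d)}$.
\end{prop}

\begin{proof}
Otherwise there are $u_n=e^{it\Delta}\phi_n$ with $\|\phi_n\|_{L^2}=1$ and
$\|\chi u_n\|_{L^2_{t,x}}\leq1/n$. For every $h\in L^2$ we have
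$\sum_{\eta\in\Gamma^*}\|e^{-i\eta\cdot x}h\|_{H^{-d}}^2=C_0\|h\|_{L^2}^2$, with
$C_0<\infty$. Hence
\[ \sum_\eta\Big(\|e^{-i\eta\cdot x}\phi_n\|_{H^{-d}}^2
+n^2\|e^{-i\eta\cdot x}\chi u_n\|_{L^2H^{-d}}^2\Big)\leq
2C_0\sum_\eta|\hat\phi_n(\eta)|^2 . \]
There is therefore $\eta_n$, with $\hat\phi_n(\eta_n)\neq0$, for which the term on
the left is at most $2C_0|\hat\phi_n(\eta_n)|^2$. Put
\[ v_n(t,x)=\frac{e^{i|\eta_n|^2t}}{\hat\phi_n(\eta_n)}
\big(e^{-i\eta_n\cdot x}u_n\big)(t,x+2t\eta_n),\qquad
\chi_n(t,x)=\chi(x+2t\eta_n). \]
The $v_n$ are free solutions of mean $1$, bounded in $H^{-d}$, and
$\chi_nv_n\to0$ in $L^2H^{-d}$. Along a subsequence $v_n\to v$ in
$C([0,T];H^{-d-1})$, and $\nu\cdot\eta_n\to l_\nu\in[-\infty,\infty]$ for each
$\nu\in\Gamma^*$. The Riemann--Lebesgue lemma gives
\[ \tilde\chi v=0,\qquad\tilde\chi(t,x):=\sum_{|l_\nu|<\infty}\hat\chi(\nu)
e^{i\nu\cdot x+2itl_\nu}. \]
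The function $\tilde\chi$ is continuous, smooth in $x$, and of mean $1$. Hence $v$
vanishes on a non-empty open set $I'\times\Omega'$. The only characteristic
hyperplanes of $L$ are those on which $t$ is constant, so by Holmgren's theorem
\cite[Theorem 8.6.8]{Ho} $v$ vanishes on $I'\times\T^d$. This is impossible, as
$v$ has mean $1$.
\end{proof}

\end{document}
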